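# On the complexity of Brascamp–Lieb constants

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brascamp–Lieb inequalities unify many classical inequalities of analysis and geometry. The known algorithms for their optimal constants are polynomial when the exponents are written in unary, and the case of binary exponents has remained open. We determine the complexity of this case. We give a deterministic algorithm that decides finiteness of the constant and computes $k$ bits of its logarithm with a number of arithmetic operations polynomial in $k$ and the binary input length. It uses entropic regularization and an exponential change of variables to express a scaling step as a semidefinite program, and it takes an exponentially long step whenever that program stalls. Conversely, we encode any integer given by an arithmetic circuit in the constant of a datum whose maps have rank at most three. Computing Brascamp–Lieb constants is therefore polynomial-time equivalent to PosSLP, the problem of deciding the sign of such an integer.

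## 1. Introduction

A *Brascamp–Lieb datum* consists of linear maps $B_j:\mathbb R^n\to\mathbb R^{n_j}$ and exponents $p_j>0$, for $j=1,\dots,m$. Its *constant* $\mathrm{BL}(B,p)$ is the least $C\in(0,+\infty]$ such that
$$\int_{\mathbb R^n}\prod_{j=1}^m f_j(B_jx)^{p_j}\,dx\;\le\; C\prod_{j=1}^m\Big(\int_{\mathbb R^{n_j}}f_j\Big)^{p_j}$$
for all non-negative integrable $f_j$ (Brascamp and Lieb 1976). The inequalities of Hölder, Young and Loomis–Whitney are special cases. The structure of these inequalities is well understood: Gaussian functions determine the constant (Lieb 1990), and its finiteness is characterized by dimension inequalities over all subspaces (Bennett et al. 2008).

Less is known about computation. Garg et al. (2018) decide finiteness and approximate the constant by a reduction to operator scaling. The reduction multiplies the dimension by the common denominator of the exponents, so the algorithm is only pseudo-polynomial. They leave open whether the running time can be made polynomial in the bit length of the exponents and of the accuracy. This question matters even for the geometry of the problem, because the polytope of exponents with a finite constant can have vertices with exponentially large denominators.

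Our starting point is an idea that Grand-Clément and Petrik (2022) developed for robust Markov decision processes. They add an entropic penalty to a monotone fixed-point equation and pass to exponential variables. The subsolutions then form a convex set, whose largest element is the fixed point. We apply this idea to matrices, with the semidefinite order. As in their work, a single convex program needs enormous numbers to be accurate. We overcome this by solving a sequence of strongly regularized programs and treating the large numbers separately. We make three **main contributions**.

***A polynomial algorithm in the arithmetic model.*** For a datum of binary length $L$, we decide whether the constant is finite, and if so compute its logarithm within $2^{-k}$, using $\mathrm{poly}(L,k)$ arithmetic operations and comparisons (Theorem 5.5).

***An exact classification in the Turing model.*** Given an arithmetic circuit computing an integer $v$, we construct a datum whose constant is exactly $|v|^{-q}$ for an explicit $q>0$. Together with our algorithm, this shows that computing the constant is polynomial-time Turing equivalent to PosSLP (Theorem 6.2). Thus a polynomial-time Turing algorithm exists if and only if PosSLP is in P. Deciding finiteness is already as hard as polynomial identity testing.

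***An unconditional obstruction.*** We exhibit data for which every Gaussian within a constant factor of optimal has a doubly exponential condition number (Corollary 6.4). No method that writes such a Gaussian with ordinary binary fractions can be polynomial.

*Outline.* Section 2 reviews related work and Section 3 gives background. Section 4 derives the convex program, Section 5 builds the algorithm on it, and Section 6 proves the lower bounds. Three technical proofs appear in the appendices.

### 1.1. Notation

We write $\langle\cdot,\cdot\rangle$ for the trace inner product, $\|\cdot\|$ for the Frobenius norm and $\preceq$ for the semidefinite order. All projectors are orthogonal. For a tuple of matrices $A=(A_1,\dots,A_m)$, we set $\|A\|^2=\sum_j\|A_j\|^2$. Expressions linear in a tuple, such as $gAg^{-1}$ or $[\zeta,A]=\zeta A-A\zeta$, are taken componentwise. Products of two tuples are summed over $j$, so that $AA^\top=\sum_jA_jA_j^\top$.

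## 2. Literature review

***Algorithms for Brascamp–Lieb constants.*** Let $Q$ be the common denominator of the exponents. The algorithm of Garg et al. (2018) runs in time $\mathrm{poly}(L,Q,2^k)$. The operator scaling method of Allen-Zhu et al. (2018) makes the dependence on $k$ polynomial, but keeps the dependence on $Q$. With binary exponents, the constant can be computed in polynomial time for maps of rank one (Straszak and Vishnoi 2019), and finiteness can be decided for maps of rank two (Franks et al. 2023, Hirai et al. 2025). Recent first-order methods for general moment polytopes are given by Doğan et al. (2026). We are not aware of an earlier polynomial arithmetic bound or hardness result for general data. Franks and Reichenbach (2021) prove exponential diameter bounds for tensor scaling, a different problem, at high accuracy.

***Regularization and hidden convexity.*** Section 4 follows the scheme of Grand-Clément and Petrik (2022). Weber and Sra (2022) already use the monotonicity of the Brascamp–Lieb fixed-point map, together with a regularization, to analyze Picard iteration. Allen-Zhu et al. (2018) also solve regularized problems, by a second-order method.

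***Scaling with long steps.*** Linial et al. (2000) scale a matrix by finding a large gap among the errors of its marginals and rescaling one side of the gap. Dadush and Ramachandran (2024) extend this to frames. We borrow this step. In our setting the two sides are subspaces, and rescaling them creates off-diagonal errors that can far exceed the gain. Our new ingredient is to correct the subspace first. The correction uses the Riccati equation for invariant subspaces (Stewart 1973) and a commutator identity familiar from moment maps (Ness 1984).

***Arithmetic circuits.*** Allender et al. (2009) introduce PosSLP, and Tarasov and Vyalyi (2008) reduce it to exact semidefinite feasibility. Our hardness result concerns approximation to polynomially many bits. Its gadgets are versions of von Staudt's constructions, and their analysis is inspired by the factorization along critical subspaces in Bennett et al. (2008).

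## 3. Preliminaries on arithmetic computation and scaling

### 3.1. Arithmetic algorithms

A *straight-line program* defines integers $v_1,\dots,v_K$, each equal to $1$ or to the sum, difference or product of two earlier ones. PosSLP asks whether $v_K>0$, and EquSLP asks whether $v_K=0$.

An *arithmetic algorithm* performs $+,-,\times,\div$ and comparisons on rational numbers at unit cost. It has no floor operation, but it can round a number of magnitude at most $2^\ell$ to $\ell$ binary places by bisection, and it can simulate a Turing machine.

We use three results of Allender et al. (2009). An arithmetic algorithm with polynomially many operations can be simulated in polynomial time with a PosSLP oracle. PosSLP lies in the counting hierarchy. EquSLP is polynomial-time equivalent to identity testing for arithmetic circuits over $\mathbb Z$.

### 3.2. The constant as a scaling problem

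The input is a rational datum of binary length $L$, so $Q\le2^L$. We assume that each $B_j$ is surjective and that $\sum_jp_jn_j=n$. These conditions are easy to test, and the constant is infinite if one fails. Lieb (1990) proves that
$$\mathrm{BL}(B,p)^2=\sup_{M_j\succ0}\ \frac{\prod_j(\det M_j)^{p_j}}{\det\big(\sum_jp_jB_j^\top M_jB_j\big)}.$$

Let $N=n+\sum_jn_j$, and split $\mathbb R^N$ into blocks $0,1,\dots,m$ of sizes $n,n_1,\dots,n_m$. Let $\mathcal B$ be the space of block-diagonal matrices. Let $A_j$ be the $N\times N$ matrix with $B_j$ in block $(j,0)$ and zeros elsewhere. Below, $A$ denotes any tuple with this block pattern, and the $B_j$ are its blocks. Conjugation by an invertible $g\in\mathcal B$ preserves the pattern.

For such a $g$, put $X=(g_0^\top g_0)^{-1}$ and $W_j=g_j^\top g_j$, and define
$$\Phi_A(g)=\sum_j\operatorname{tr}(W_jB_jXB_j^\top)-\log\det X-\sum_jp_j\log\det W_j.\tag{3.1}$$
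The first sum equals $\|gAg^{-1}\|^2$. Minimizing first over $X$ and setting $W_j=p_jM_j$ gives
$$\inf\Phi_A=n-\sum_jp_jn_j\log p_j-2\log\mathrm{BL}(B,p).\tag{3.2}$$
Minimizing first over the $W_j$ then gives
$$-2\log\mathrm{BL}(B,p)=\inf_{X\succ0}\varphi(X),\qquad\varphi(X)=\sum_jp_j\log\det(B_jXB_j^\top)-\log\det X.\tag{3.3}$$

Let $\Sigma=\operatorname{diag}(-I,p_1I,\dots,p_mI)$, which has trace zero and commutes with $\mathcal B$. We define the *residual* and the *optimality gap* by
$$\mu(A)=AA^\top-A^\top A-\Sigma,\qquad\Delta(A)=\Phi_A(I)-\inf\Phi_A.$$
The residual is a symmetric element of $\mathcal B$ with trace zero. Its blocks are $I-\sum_jB_j^\top B_j$ and $B_jB_j^\top-p_jI$. Since $\Phi_{gAg^{-1}}(h)-\Phi_A(hg)$ does not depend on $h$,
$$\Delta(gAg^{-1})=\Phi_A(g)-\inf\Phi_A.\tag{3.4}$$

We need one published bound.

**Proposition 3.1 (Garg et al. 2018).** *If $\mathrm{BL}(B,p)$ is finite, then $\log\mathrm{BL}(B,p)\le\mathrm{poly}(L,Q)$.*

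By (3.2), a finite initial gap is therefore at most $2^{\mathrm{poly}(L)}$. The next lemma shows that it suffices to make the residual exponentially small. We prove it in Appendix A by a standard argument from matrix scaling.

**Lemma 3.2.** *Let $\delta=\sqrt N\,\|\mu(A)\|$. If $Q\delta\le1/2$, then $\Delta(A)\le3nQ\delta$. In particular, the constant is finite.*

## 4. A convex program for the entropy-regularized problem

### 4.1. The regularized operator

For a symmetric $\xi\in\mathcal B$, write $A^\xi=e^{\xi/2}Ae^{-\xi/2}$. With $g=e^{\xi/2}$, the variables in (3.1) are the exponentials $X=e^{-\xi_0}$ and $W_j=e^{\xi_j}$.

The relative entropy of the Gaussian law $\mathcal N(0,W)$ with respect to $\mathcal N(0,I)$ is $\frac12(\operatorname{tr}(W-I)-\log\det W)$. Fix $\lambda>0$, and add $2\lambda$ times this quantity to (3.1) for each of $X,W_1,\dots,W_m$. The stationarity conditions are
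$$W_j=(p_j+\lambda)(B_jXB_j^\top+\lambda I)^{-1},\qquad(1+\lambda)X^{-1}=\lambda I+\sum_jB_j^\top W_jB_j.\tag{4.1}$$
In terms of $\xi$, they read
$$\mu(A^\xi)+\lambda\psi(\xi)=0,\qquad\psi(\xi)=\operatorname{diag}\big(I-e^{-\xi_0},\,e^{\xi_1}-I,\dots,e^{\xi_m}-I\big).\tag{4.2}$$
Eliminating the $W_j$ from (4.1) leaves the equation $X=G(X)$, where
$$G(X)=(1+\lambda)\Big(\lambda I+\sum_j(p_j+\lambda)B_j^\top(B_jXB_j^\top+\lambda I)^{-1}B_j\Big)^{-1}.$$

### 4.2. Semidefinite formulation in the exponential variable

**Theorem 4.1.** *The set $\mathcal C=\{X\succ0:X\preceq G(X)\}$ is convex, and within the positive definite cone it is described by one linear matrix inequality. It has a largest element $X^\star$, and $G(X^\star)=X^\star$. Hence $X^\star$ is the unique solution of the convex program*
$$\max\{\operatorname{tr}X:X\in\mathcal C\}.\tag{4.3}$$

*Proof.* Inversion reverses the order. So for $X\succ0$, the inequality $X\preceq G(X)$ is equivalent to $XG(X)^{-1}X\preceq X$, that is, to
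$$\lambda X^2+\sum_j(p_j+\lambda)XB_j^\top(B_jXB_j^\top+\lambda I)^{-1}B_jX\preceq(1+\lambda)X.$$
Put $Y_j=(B_jXB_j^\top+\lambda I)/(p_j+\lambda)$, which is affine in $X$. By Schur complements, the last inequality is equivalent to
$$\begin{pmatrix}(1+\lambda)X&X&XB_1^\top&\cdots&XB_m^\top\\X&\lambda^{-1}I\\B_1X&&Y_1\\\vdots&&&\ddots\\B_mX&&&&Y_m\end{pmatrix}\succeq0.$$

The map $G$ is continuous and order-preserving on the semidefinite cone, and $0\prec G(0)\preceq G(X)\preceq U$, where $U=(1+1/\lambda)I$. The iterates $G^i(U)$ therefore decrease to a fixed point $X^\star\succ0$. If $X\in\mathcal C$, then $X\preceq U$, and induction gives $X\preceq G^i(U)$ for all $i$. Thus $X\preceq X^\star$. ∎

The ellipsoid method now solves (4.2) to high accuracy. The details are in Appendix B.

**Corollary 4.2.** *Let $\ell\ge L$ and $\|A\|\le2^\ell$, and let $\lambda,\delta>0$ be rationals of bit length at most $\ell$. With $\mathrm{poly}(\ell)$ operations, an arithmetic algorithm finds a positive definite $g\in\mathcal B$ of bit length $\mathrm{poly}(\ell)$ such that $\xi=2\log g$ satisfies $\|\mu(A^\xi)+\lambda\psi(\xi)\|\le\delta$.*

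### 4.3. The effect of one regularized step

Let $\varepsilon>0$ and $0<\rho\le1/100$. A *$(\rho,\varepsilon)$-step* replaces $A$ by $A'=A^\xi$, where $\xi$ comes from Corollary 4.2 with $\lambda=\varepsilon/\rho$ and $\delta=\rho^2\varepsilon$.

The next proposition has two uses. It shows that a step can stall only if $A$ almost commutes with $\xi$. It also shows that a step removes any part of the residual that is controlled by commutators.

**Proposition 4.3.** *Let $\beta,\eta\ge0$ satisfy $\beta\le\varepsilon$ and $\eta^2\le\rho\varepsilon$. Suppose that*
$$|\langle\mu(A),\zeta\rangle|\le\beta\|\zeta\|+\eta\|[\zeta,A]\|\quad\text{for all symmetric }\zeta\in\mathcal B.\tag{4.4}$$
*Then a $(\rho,\varepsilon)$-step has the following properties.*

1. *$\|\xi\|\le2\rho$, $\ \|\mu(A')+\lambda\xi\|\le5\rho\varepsilon$, and $\Delta(A')\le\Delta(A)+\varepsilon$.*
2. *If $\|\mu(A')\|>\varepsilon/2$, then*
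$$\|\mu(A')\|+\frac{\|[\xi,A]\|^2}{8\rho}\le\beta+10\rho^2\varepsilon+\frac{3\eta^2}{\rho}.$$

*Proof.* Let $\zeta=s\xi$ with $0\le s\le1$. Work in an orthonormal eigenbasis of $\xi$. Let $\alpha_{uv}=\sum_j(A_j)_{vu}^2$, and let $\tau_{uv}$ be the $v$-th eigenvalue of $\zeta$ minus the $u$-th. Then
$$\langle\mu(A^\zeta)-\mu(A),\zeta\rangle=\sum_{u,v}\alpha_{uv}\tau_{uv}(e^{\tau_{uv}}-1),\qquad\|[\zeta,A]\|^2=\sum_{u,v}\alpha_{uv}\tau_{uv}^2.\tag{4.5}$$
In this basis, $\langle\mu(A^{s\xi}),\xi\rangle$ and $\langle\psi(s\xi),\xi\rangle$ are sums of non-decreasing functions of $s$. Comparing with $s=1$ gives
$$\langle\mu(A^\zeta)+\lambda\psi(\zeta),\zeta\rangle\le\delta\|\zeta\|.$$

Suppose that $r=\|\zeta\|\le2\rho$, and put $h=\|[\zeta,A]\|$. Since $|\tau_{uv}|\le4\rho$, the first sum in (4.5) is at least $h^2/2$. Using (4.4) and $\eta h\le\eta^2+h^2/4$, we obtain
$$\lambda\langle\psi(\zeta),\zeta\rangle+h^2/4\le(\beta+\delta)r+\eta^2.\tag{4.6}$$
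Also $\|\psi(\zeta)-\zeta\|\le r^2$. If $r=2\rho$, the left side of (4.6) is at least $3.9\rho\varepsilon$ and the right side is at most $3.1\rho\varepsilon$. Hence $\|\xi\|<2\rho$, and from now on we take $\zeta=\xi$.

We have $\|\mu(A')+\lambda\xi\|\le\lambda r^2+\delta\le5\rho\varepsilon$. The derivative of $s\mapsto\Phi_A(e^{s\xi/2})$ is $\langle\mu(A^{s\xi}),\xi\rangle$. On $[0,1]$ it is at most $\delta r\le\varepsilon$, because $\langle\psi(\xi),\xi\rangle\ge0$. With (3.4), this proves part 1.

For part 2, the bound $\|\mu(A')\|\le\lambda(r+r^2)+\delta$ forces $r>\rho/3$. The component of $\psi(\xi)$ along $\xi$ has length $y=\langle\psi(\xi),\xi\rangle/r\ge r/2$, and the orthogonal component has norm at most $r^2$. Thus $\|\psi(\xi)\|\le y+r^3$, and $\|\mu(A')\|\le\lambda y+9\rho^2\varepsilon$. Dividing (4.6) by $r$ gives
$$\lambda y+\frac{h^2}{8\rho}\le\beta+\rho^2\varepsilon+\frac{3\eta^2}{\rho}.$$
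Part 2 follows. ∎

**Remark 4.4 (Why one program is not enough).** The eigenvalues of $X^\star$ and their inverses are bounded by a polynomial in $N$, $\|A\|$ and $1/\lambda$. Corollary 6.4 therefore shows that a single program (4.3) can need a doubly exponentially small $\lambda$. This parallels the large coefficients in the formulation of Grand-Clément and Petrik (2022).

## 5. A polynomial algorithm based on nearly invariant subspaces

We fix the following parameters, which we have not tried to optimize:
$$\omega=\frac1{4N^2},\qquad\theta=\frac\omega{100},\qquad\rho_1=10^{-9}\omega^7,\qquad\rho_2=\frac\omega{10}.$$
A *round* starts with $\|\mu(A)\|\le\varepsilon$ and must reduce the residual to $(1-\rho_1^2)\varepsilon$. Throughout the round we write $\Gamma=\omega\varepsilon$. The round begins with a $(\rho_1,\varepsilon)$-step. We say that this step *stalls* if it misses the target.

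### 5.1. Finding and correcting a subspace

Let $\Pi\in\mathcal B$ be a projector other than $0$ and $I$. With respect to $\operatorname{im}\Pi\oplus\ker\Pi$, write
$$A=\begin{pmatrix}a&b\\c&d\end{pmatrix},\qquad\Sigma=\begin{pmatrix}\Sigma_1&0\\0&\Sigma_2\end{pmatrix}.$$
The tuple $c=c(\Pi)$ vanishes exactly when $\operatorname{im}\Pi$ is invariant under every $A_j$. On the space of $Z\in\mathcal B$ with $Z=(I-\Pi)Z\Pi$, define $\mathcal DZ=dZ-Za$. Then $\mathcal D^*c=d^\top c-ca^\top$, and the blocks of $\mu=\mu(A)$ are
$$\begin{aligned}\mu_{11}&=aa^\top-a^\top a+bb^\top-c^\top c-\Sigma_1,\\\mu_{22}&=dd^\top-d^\top d+cc^\top-b^\top b-\Sigma_2,\\\mu_{21}&=-\mathcal D^*c+db^\top-b^\top a.\end{aligned}\tag{5.1}$$
Taking the trace of the first line gives
$$\|b\|^2-\|c\|^2=\langle\Pi,\mu\rangle+\langle\Pi,\Sigma\rangle.\tag{5.2}$$
We call $\Pi$ *admissible* if
$$\lambda_{\min}(\mu_{11})-\lambda_{\max}(\mu_{22})\ge3\Gamma,\qquad\|b\|^2\le\Gamma,\qquad\|c\|^2\le\Gamma/16.$$

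**Lemma 5.1.** *Suppose that the first step stalls, and let $A$ now denote its output. Then $\|\mu(A)\|\le(1+10\rho_1^2)\varepsilon$. With polynomially many operations, one can compute a projector $\Pi_0\in\mathcal B$ such that:*

1. *$\|c(\Pi_0)\|\le10^{-4}\omega^2\sqrt\Gamma$.*
2. *Every projector $\Pi\in\mathcal B$ with $\|\Pi-\Pi_0\|\le\omega/8$ and $\|c(\Pi)\|\le\|c(\Pi_0)\|$ is admissible.*

*Proof.* Apply Proposition 4.3 with $\beta=\varepsilon$ and $\eta=0$. It gives the bound on $\|\mu\|$. Since the step stalls, it also bounds the squared norm of the commutator before the step by $88\rho_1^3\varepsilon$. The step multiplies this quantity by at most $e^{4\rho_1}$, so $\|[\xi,A]\|^2\le100\rho_1^3\varepsilon$.

Put $M=-\lambda\xi$. Then $\|M\|\le2\varepsilon$ and $\|\mu-M\|\le5\rho_1\varepsilon$. The matrix $\mu$ has trace zero and norm at least $0.99\varepsilon$, so its extreme eigenvalues differ by at least $0.99\varepsilon/\sqrt N$. Hence two consecutive eigenvalues of $M$ differ by at least $0.9\varepsilon/N^{3/2}\ge4.8\Gamma$.

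We locate numerically a gap of width at least $4\Gamma$. Let $\Pi_*\in\mathcal B$ be the spectral projector of $M$ above it, with blocks $b_*,c_*$. Eigenvalues of $\xi$ on opposite sides differ by at least $4\omega\rho_1$, so
$$\|b_*\|^2+\|c_*\|^2\le\frac{100\rho_1^3\varepsilon}{(4\omega\rho_1)^2}=6.25\cdot10^{-9}\,\omega^4\Gamma.$$

Now $\Pi_*$ is a spectral projector of the explicit rational matrix $e^{\xi/2}$, across a gap of width $1/\mathrm{poly}(N)$. We approximate a basis of its image block by block, and let $\Pi_0$ be the exact projector onto the span. Polynomially many bits suffice to ensure part 1 and $\|\Pi_0-\Pi_*\|\le\omega/8$.

Let $\Pi$ be as in part 2, so that $\|\Pi-\Pi_*\|\le\omega/4$. A unit vector of $\operatorname{im}\Pi$ has a component of norm at most $\omega/4$ in $\ker\Pi_*$. The same holds with images and kernels exchanged. Therefore
$$\lambda_{\min}(\mu_{11})-\lambda_{\max}(\mu_{22})\ge4\Gamma-8\varepsilon(\omega/4)^2-10\rho_1\varepsilon\ge3\Gamma.$$
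The two projectors have equal ranks in each block, so $\langle\Pi,\Sigma\rangle=\langle\Pi_*,\Sigma\rangle$. By (5.2),
$$\|b\|^2\le\|c\|^2+\|b_*\|^2+2\varepsilon\cdot\omega/4\le\Gamma.$$
The bound on $\|c\|$ follows from part 1. ∎

Admissibility has two consequences. The operator $\mathcal D$ is bounded below, and $c$ cannot be extremely small unless the optimality gap is large. For $t\ge1$, let $g_t=\Pi+t(I-\Pi)$. Conjugation by $g_t$ replaces $(a,b,c,d)$ by $(a,b/t,tc,d)$.

**Lemma 5.2.** *Let $\Pi$ be admissible.*

1. *$\|\mathcal DZ\|^2\ge\Gamma\|Z\|^2$ for all $Z$ in the domain of $\mathcal D$.*
2. *$\Phi_A(g_t)-\Phi_A(I)\le t^2\|c\|^2-\Gamma\log t$ for all $t\ge1$.*
3. *If $\Delta(A)$ is finite, then $\|c\|\ge\sqrt\Gamma\,\exp(-1-\Delta(A)/\Gamma)$.*

*Proof.* When we expand the following squares, the cross terms cancel:
$$\|dZ-Za\|^2-\|d^\top Z-Za^\top\|^2=\langle Z^\top Z,aa^\top-a^\top a\rangle-\langle ZZ^\top,dd^\top-d^\top d\rangle.$$
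By (5.1),
$$aa^\top-a^\top a\succeq\mu_{11}+\Sigma_1-\|b\|^2I,\qquad dd^\top-d^\top d\preceq\mu_{22}+\Sigma_2+\|b\|^2I.$$
The contributions of $\Sigma$ cancel because $Z$ commutes with $\Sigma$. Thus $\|\mathcal DZ\|^2\ge(3\Gamma-2\|b\|^2)\|Z\|^2$, which proves part 1.

Let $T=\operatorname{tr}\mu_{11}=-\operatorname{tr}\mu_{22}$, and let $r$ be the rank of $\Pi$. Comparing the mean eigenvalues of the two blocks gives $T/r+T/(N-r)\ge3\Gamma$, so $T\ge3\Gamma/2$. By (5.2), $\langle\Pi,\Sigma\rangle\le-\Gamma/2$. Part 2 follows from
$$\Phi_A(g_t)-\Phi_A(I)=(t^2-1)\|c\|^2+(t^{-2}-1)\|b\|^2+2\langle\Pi,\Sigma\rangle\log t.$$

If $c=0$, part 2 gives $\Delta(A)=+\infty$. Otherwise, taking $t=\sqrt\Gamma/\|c\|$ gives part 3. ∎

We would like to conjugate by $g_t$ until $tc$ is large enough to reduce the residual. The obstacle is the term $\mathcal D^*c$ in (5.1), which also grows with $t$. We therefore first rotate $\Pi$ until $c$ is almost orthogonal to the range of $\mathcal D$.

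**Lemma 5.3.** *In the setting of Lemma 5.1, suppose that $\Delta(A)$ is finite. Starting from $\Pi_0$, one can compute an admissible projector with $c\ne0$ and*
$$|\langle c,\mathcal DY\rangle|\le\theta\,\|c\|\,\|\mathcal DY\|\quad\text{for all }Y\text{ in the domain of }\mathcal D.\tag{5.3}$$
*The number of operations is polynomial in $N$, $\log(2+\|A\|/\sqrt\Gamma)$ and $\log(2+\Delta(A)/\Gamma)$.*

The proof, in Appendix C, applies the Gauss–Newton method to $\|c\|^2$. While (5.3) fails, $\|c\|$ decreases linearly and then quadratically. It would soon fall below the bound in Lemma 5.2, even though that bound may be doubly exponentially small.

### 5.2. The long step

**Lemma 5.4.** *Let $\Pi$ be admissible and satisfy (5.3). Let $t\ge1$ satisfy $\Gamma/4\le t^2\|c\|^2<\Gamma$. Then $\hat A=g_tAg_t^{-1}$ satisfies (4.4) with*
$$\beta=\sqrt{\|\mu(A)\|^2-\Gamma^2}+4\theta\Gamma,\qquad\eta=2\theta\sqrt\Gamma.$$
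*Moreover, $\Delta(\hat A)\le\Delta(A)+\Gamma$.*

*Proof.* The last claim follows from part 2 of Lemma 5.2. Define
$$E_1=(1-t^{-2})bb^\top+(t^2-1)c^\top c,\qquad E_2=(1-t^{-2})b^\top b+(t^2-1)cc^\top.$$
These matrices are positive semidefinite and have the same trace $s$, with $3\Gamma/16\le s\le2\Gamma$. By (5.1), $\mu(\hat A)=\nu+\nu'$, where
$$\nu=\begin{pmatrix}\mu_{11}-E_1&\mu_{12}/t\\\mu_{21}/t&\mu_{22}+E_2\end{pmatrix},\qquad\nu'=-(t-t^{-1})\begin{pmatrix}0&(\mathcal D^*c)^\top\\\mathcal D^*c&0\end{pmatrix}.$$

Admissibility gives $\langle\mu_{11},E_1\rangle-\langle\mu_{22},E_2\rangle\ge3\Gamma s$. Since $\|E_i\|\le s$,
$$\|\nu\|^2\le\|\mu\|^2-6\Gamma s+2s^2\le\|\mu\|^2-\Gamma^2.$$

For a symmetric $\zeta\in\mathcal B$, condition (5.3) gives
$$|\langle\nu',\zeta\rangle|\le2t\,|\langle c,\mathcal D\zeta_{21}\rangle|\le2\theta\sqrt\Gamma\,\|\mathcal D\zeta_{21}\|.$$
The lower left block of $[\zeta,\hat A]$ is $-\mathcal D\zeta_{21}+t(\zeta_{22}c-c\zeta_{11})$. Hence
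$$\|\mathcal D\zeta_{21}\|\le\|[\zeta,\hat A]\|+2\sqrt\Gamma\,\|\zeta\|.$$
Adding the bounds for $\nu$ and $\nu'$ proves (4.4). ∎

The residual of $\hat A$ may be much larger than $\varepsilon$. However, its large part is of the kind that Proposition 4.3 removes.

### 5.3. The algorithm and its complexity

Start from the input tuple, with an integer $\varepsilon\le2^{\mathrm{poly}(L)}$ such that $\varepsilon\ge\max\{1,\|\mu(A)\|\}$. Repeat the following round until $\varepsilon\le\varepsilon_f:=2^{-k}/(3nNQ)$.

1. Take a $(\rho_1,\varepsilon)$-step.
2. If it stalls:
   - compute the projector of Lemma 5.3;
   - conjugate by $g_t$, where $t$ is the power of two with $\Gamma/4\le t^2\|c\|^2<\Gamma$;
   - take a $(\rho_2,\varepsilon)$-step.
3. Replace $\varepsilon$ by $(1-\rho_1^2)\varepsilon$.

All conjugations are exact. Rounding is used only to choose the matrices by which we conjugate.

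**Theorem 5.5.** *There is a deterministic arithmetic algorithm that, given a datum of binary length $L$ and an integer $k\ge1$, decides whether $\mathrm{BL}(B,p)$ is finite and, if so, outputs $\log\mathrm{BL}(B,p)$ within $2^{-k}$. It uses $\mathrm{poly}(L,k)$ operations.*

*Proof.* Suppose first that the constant is finite.

*Progress.* We show that $\|\mu(A)\|\le\varepsilon$ at the start of every round. Only a round that stalls needs an argument. By Lemmas 5.1 and 5.4, the tuple after the long step satisfies (4.4) with
$$\beta\le\big(1-\tfrac12\omega^2+11\rho_1^2+0.04\,\omega^2\big)\varepsilon\le\varepsilon,\qquad\eta^2=4\cdot10^{-4}\omega^3\varepsilon\le\rho_2\varepsilon.$$
By Proposition 4.3, the residual after the last step has norm at most $\varepsilon/2$, or at most
$$\beta+0.1\,\omega^2\varepsilon+0.012\,\omega^2\varepsilon\le(1-\omega^2/4)\varepsilon.$$
Both bounds are below $(1-\rho_1^2)\varepsilon$.

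*Cost.* There are $\mathrm{poly}(L,k)$ rounds, so every value of $\varepsilon$ has polynomial bit length. At the start of a round, $\|A\|^2\le n+\sqrt N\varepsilon$. A regularized step multiplies $\|A\|^2$ by at most $2$, and the long step adds at most $\Gamma$. Corollary 4.2 therefore always applies with $\ell=\mathrm{poly}(L,k)$.

A round increases $\Delta$ by at most $3\varepsilon$. With Proposition 3.1, this gives $\Delta/\Gamma\le2^{\mathrm{poly}(L,k)}$ throughout, so Lemma 5.3 has polynomial cost. By Lemma 5.2, $\log t\le1+\Delta/\Gamma$. The integer $\log_2t$ thus has polynomially many bits, and we find it by repeated squaring and bisection.

*Output.* Let $g$ be the product of all the conjugating matrices, and let $A^{\rm in}$ be the input tuple. Lemma 3.2 and (3.4) give
$$0\le\Phi_{A^{\rm in}}(g)-\inf\Phi_{A^{\rm in}}\le2^{-k}.$$
The log-determinants in $\Phi_{A^{\rm in}}(g)$ are sums over the steps. Each term is the logarithm of a rational of polynomial bit length, or an explicit multiple of $\log2$. We can evaluate them to polynomially many bits, and (3.2) gives the answer.

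*Infinite constants.* On a general input, run the procedure with the polynomial operation budget just established. If it finishes with $\|\mu(A)\|\le\varepsilon_f$, then Lemma 3.2 shows that the constant is finite. In every other case, including an undefined operation, the analysis above shows that the constant is infinite. ∎

## 6. Lower bounds for maps of rank at most three

We now show that exact arithmetic cannot be avoided.

**Theorem 6.1.** *Given a straight-line program of length $K$ with output $v$, one can construct in polynomial time a datum and a rational $q$ with $2^{-O(K)}\le q\le1/2$ such that*
$$\mathrm{BL}(B,p)=|v|^{-q},$$
*where $0^{-q}=+\infty$. All matrix entries lie in $\{0,\pm1\}$, and all $n_j\le3$.*

*Proof.* We may assume that the two operands of each gate are distinct gates, since an operand can be copied by multiplying it by a new constant $1$. We also delete the gates that do not feed the output. We keep the name $K$ for the new length.

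*The datum.* Let $P_u\le2^K$ be the number of directed paths from gate $u$ to gate $K$, with $P_K=1$. Put $q=1/(2\max_uP_u)$ and $w_u=qP_u\in(0,1/2]$. Then
$$w_K=q,\qquad w_i=\sum_{u:\ i\text{ is an operand of }u}w_u\quad(i<K).\tag{6.1}$$

Take $n=2K$, with coordinates $(s_u,t_u)$ for $u=1,\dots,K$. For every $u$, include the map $(s_u,t_u)$ with exponent $1-w_u$. Also include the following *gate map* with exponent $w_u$.

| Gate | Map |
|---|---|
| $v_u=1$ | $t_u-s_u$ |
| $v_u=v_i\pm v_j$ | $(s_i-s_u,\ \ s_j-s_u,\ \ t_i\pm t_j-t_u)$ |
| $v_u=v_iv_j$ | $(s_i-s_u,\ \ t_i-s_j,\ \ t_j-t_u)$ |

Finally, include the *output map* $t_K$ with exponent $q$. All these maps are surjective. Summing (6.1) shows that $\sum_uw_u$ equals $q$ plus twice the total weight of the non-constant gates. This is equivalent to $\sum_jp_jn_j=2K$.

*A change of coordinates.* For the analysis only, put $r_u=t_u-v_us_u$. This substitution has determinant one. After row operations of determinant $\pm1$, the three types of gate map become
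$$r_u,\qquad(s_i-s_u,\ s_j-s_u,\ r_u-r_i\mp r_j),\qquad(s_i-s_u,\ s_j-v_is_u-r_i,\ r_u-r_j-v_jr_i).\tag{6.2}$$

Regard the coordinates as a Gaussian vector with covariance $X\succ0$. Write $H(\cdot)$ for the log-determinant of a covariance matrix, and $H(\cdot\mid\cdot)$ for that of a conditional covariance matrix. These quantities satisfy the chain rule and decrease under conditioning. Let $r=(r_1,\dots,r_K)$, and define
$$R_u=H(r_u\mid r_1,\dots,r_{u-1}),\qquad S_u=H(s_u\mid s_{u+1},\dots,s_K,r).$$
Then $\log\det X=\sum_u(R_u+S_u)$.

*Lower bound on $\varphi$.* We have $H(s_u,t_u)=H(s_u,r_u)\ge R_u+S_u$. A constant gate has $H(r_u)\ge R_u$. For any other gate, condition the last entry in (6.2) on $r_1,\dots,r_{u-1}$, and the first two entries on $(s_u,r)$. Since $i,j<u$ and $i\ne j$, the value of $H$ on the gate map is at least
$$R_u+H(s_i,s_j\mid s_u,r)\ge R_u+S_i+S_j.$$
If $v\neq0$, the output map has $H(t_K)\ge H(t_K\mid r)=S_K+2\log|v|$.

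Add these bounds, weighted by the exponents. By (6.1), each $R_u$ and each $S_u$ receives total weight one. Hence $\varphi(X)\ge2q\log|v|$.

*Upper bound on $\inf\varphi$.* Take $r_1,\dots,r_K,s_K,\dots,s_1$ independent, with variances $z,z^2,\dots,z^{2K}$ in this order, and let $z\to\infty$. Then $H(s_u,t_u)=R_u+S_u$. In each entry of (6.2), the first term dominates the others. By Hadamard's inequality, the bounds for the gate maps are attained up to $o(1)$. Finally, $H(t_K)-S_K$ tends to $2\log|v|$, which is $-\infty$ if $v=0$.

Thus $\inf\varphi=2q\log|v|$, and (3.3) concludes the proof. ∎

Combining the two halves of the paper gives our main theorem.

**Theorem 6.2.** *The following problem is polynomial-time Turing equivalent to PosSLP: given a rational datum in binary and $k$ in unary, report that $\mathrm{BL}(B,p)$ is infinite or output its logarithm within $2^{-k}$. This remains true for maps of rank at most three with entries in $\{0,\pm1\}$.*

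*Proof.* Theorem 5.5 and the simulation recalled in Section 3.1 reduce the problem to PosSLP.

Conversely, by Theorem 6.1, one oracle call with $k=O(K)$ detects $v=0$ or gives $\log|v|$ within $0.1$. If $v\ne0$, we obtain an integer $e\ge0$ with $|v|/2\le2^e\le2|v|$. Since $e$ has $O(K)$ bits, the integers $v\pm2^e$ have programs of length $O(K)$.

If $v>0$, then $|v+2^e|\ge3|v-2^e|$. If $v<0$, then $|v-2^e|\ge3|v+2^e|$. Two more calls distinguish these cases. ∎

**Corollary 6.3.** *Deciding whether $\mathrm{BL}(B,p)$ is infinite is EquSLP-hard and lies in $\mathrm P^{\mathrm{PosSLP}}$, hence in the counting hierarchy.*

This follows directly from Theorems 5.5 and 6.1. In particular, a deterministic polynomial-time finiteness test would derandomize identity testing for arithmetic circuits.

Our last result needs no complexity assumption. By (3.3), a covariance matrix $X$ certifies the lower bound $e^{-\varphi(X)/2}$ on the constant.

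**Corollary 6.4.** *For every $\ell\ge1$, there is a datum of length $\mathrm{poly}(\ell)$ with constant $1$ such that every $X$ with $e^{-\varphi(X)/2}\ge2^{-1/4}$ has condition number at least $2^{2^\ell}$.*

*Proof.* Start from $1+1$ and square $\ell$ times, making one copy before each squaring. Then $v=2^{2^\ell}$ and $q=2^{-\ell-1}$. In the datum of Theorem 6.1, replace the output map $t_K$ by $s_K$. The same proof, with $H(s_K)\ge S_K$, shows that the new constant is $1$.

Let $\kappa$ be the condition number of $X$. The replacement changes $\varphi(X)$ by $q(H(s_K)-H(t_K))\ge-q\log\kappa$. The new objective therefore satisfies
$$\varphi(X)\ge2q\log v-q\log\kappa=\log2-q\log\kappa.$$
If $\varphi(X)\le\frac12\log2$, then $\log\kappa\ge2^\ell\log2$. ∎

## 7. Conclusion

Brascamp–Lieb constants with binary exponents can be computed with polynomially many arithmetic operations, and in the Turing model the problem is equivalent to PosSLP. Entropic regularization and exponential variables give a convex program for each short step. When that program stalls, its solution reveals a subspace along which one long step makes progress. The degree of our polynomial bound is large, and the algorithm is not intended for practical use.

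Three questions remain. First, we place the finiteness problem between EquSLP and PosSLP, and we do not know whether it has a randomized polynomial-time algorithm. Second, our PosSLP reduction uses high accuracy, so a constant that is promised to be finite might be easier to approximate within a fixed factor. Third, it would be interesting to find long steps for tensor scaling.

## Appendix A. Proof of Lemma 3.2

Fix $g$, and choose in each block an orthonormal eigenbasis of $g_i^\top g_i$. Index the basis of block $0$ by $u$, with eigenvalues $e^{x_u}$. Index the other basis vectors by $v$, with eigenvalues $e^{y_v}$, and let $p_v$ be the exponent of the block containing $v$. With $\alpha_{uv}=\sum_j(A_j)_{vu}^2$,
$$\Phi_A(g)=\sum_{u,v}\alpha_{uv}e^{y_v-x_u}+\sum_ux_u-\sum_vp_vy_v.$$

The marginals of $\alpha$ are $1-\mu_{uu}$ and $p_v+\mu_{vv}$. Their total deviation from $1$ and $p_v$ is at most $\delta$. So for any sets $U,V$ of indices of the two kinds,
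$$\alpha(U\times V^c)\ge|U|-p(V)-\delta.$$
If $|U|-p(V)$ is positive, it is at least $1/Q$. In all cases, therefore,
$$\alpha(U\times V^c)\ge(1-Q\delta)\,(|U|-p(V)).$$

By the max-flow min-cut theorem, there is a non-negative matrix $\pi$ with marginals exactly $1$ and $p_v$ such that $(1-Q\delta)\pi\le\alpha$. Its total mass is $n$. Using $\gamma e^s-s\ge1+\log\gamma$ for $\gamma>0$,
$$\Phi_A(g)\ge\sum_{u,v}\pi_{uv}\big((1-Q\delta)e^{y_v-x_u}-(y_v-x_u)\big)\ge n+n\log(1-Q\delta)\ge n-2nQ\delta.$$
Since $\Phi_A(I)=\|A\|^2\le n+\delta$, the lemma follows. ∎

## Appendix B. Proof of Corollary 4.2

Round the blocks of $A$ to $\ell'\ge\ell$ binary places, obtaining $\tilde A$, and consider Theorem 4.1 for $\tilde A$. The constants in the $O(\ell)$ terms below do not depend on $\ell'$.

There is an explicit $\gamma=2^{-O(\ell)}$ with $G(0)\succeq3\gamma I$. The convex body $\{X\in\mathcal C:X\succeq\gamma I\}$ contains $X^\star$ and the ball of radius $\gamma$ around $2\gamma I$. It lies in a ball of radius $2^{O(\ell)}$, and membership of a rational matrix can be tested exactly in polynomial time.

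For a convex body with a membership test and known inner and outer balls, the ellipsoid method solves the weak linear optimization problem in polynomial time (Grötschel et al. 1988, Chapter 4). It therefore returns a matrix within $2^{-\ell'}$ of a feasible $X$ with $\operatorname{tr}X\ge\operatorname{tr}X^\star-2^{-\ell'}$, in time $\mathrm{poly}(\ell')$. Since $X\preceq X^\star$, we have $\|X^\star-X\|\le\operatorname{tr}(X^\star-X)\le2^{-\ell'}$.

Define $W_j^\star$ by (4.1), and let
$$g^\star=\operatorname{diag}\big((X^\star)^{-1/2},(W_1^\star)^{1/2},\dots,(W_m^\star)^{1/2}\big).$$
All eigenvalues of these matrices lie between $2^{-O(\ell)}$ and $2^{O(\ell)}$. In this range, inverses and square roots are $2^{O(\ell)}$-Lipschitz and can be approximated in polynomial time. We thus obtain a symmetric rational $g\in\mathcal B$ within $2^{O(\ell)-\ell'}$ of $g^\star$.

The left side of (4.2) equals
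$$\mu(gAg^{-1})+\lambda\operatorname{diag}(I-g_0^{-2},\,g_1^2-I,\dots,g_m^2-I).$$
As a function of $(A,g)$, it vanishes at $(\tilde A,g^\star)$ and is $2^{O(\ell)}$-Lipschitz within distance $2^{-O(\ell)}$ of that point. If $\ell'$ is a large enough multiple of $\ell$, then $g\succ0$ and this expression has norm at most $\delta$. ∎

## Appendix C. Proof of Lemma 5.3

*The iteration.* Given an admissible $\Pi$, let $Z$ minimize $\|c+\mathcal DZ\|$. By Lemma 5.2, $Z$ is unique and $c\ne0$. Put $\sigma=\|\mathcal DZ\|/\|c\|\le1$. The tuple $-\mathcal DZ$ is the projection of $c$ onto the range of $\mathcal D$. So if $\sigma\le\theta$, then (5.3) holds and we stop.

Otherwise, replace $\Pi$ by the projector $\Pi^+\in\mathcal B$ onto the graph $\{x+Zx:x\in\operatorname{im}\Pi\}$. One iteration takes $\mathrm{poly}(N)$ exact operations of rational linear algebra.

In the decomposition given by $\Pi$, the new tuple $c^+=(I-\Pi^+)A\Pi^+$ is
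$$c^+=U_2\,(c+\mathcal DZ-ZbZ)\,U_1^\top,\tag{C.1}$$
where
$$U_1=\begin{pmatrix}I\\Z\end{pmatrix}(I+Z^\top Z)^{-1},\qquad U_2=\begin{pmatrix}-Z^\top\\I\end{pmatrix}(I+ZZ^\top)^{-1}.$$
Both matrices have operator norm at most one.

*Linear decrease.* Lemma 5.2 gives $\|Z\|\le\sigma\|c\|/\sqrt\Gamma$. By admissibility, $\|ZbZ\|\le\sigma^2\|c\|/4$. Hence
$$\|c^+\|\le\big(\sqrt{1-\sigma^2}+\sigma^2/4\big)\|c\|\le(1-\sigma^2/4)\|c\|.\tag{C.2}$$

*Admissibility is preserved.* The singular values of $Z$ are the tangents of the principal angles between the old and new subspaces, so $\|\Pi^+-\Pi\|\le2\|Z\|$. Since $\sigma>\theta$, inequality (C.2) gives
$$\|\Pi^+-\Pi\|\le\frac{2\sigma\|c\|}{\sqrt\Gamma}\le\frac{8\,(\|c\|-\|c^+\|)}{\theta\sqrt\Gamma}.$$
These bounds telescope. Every iterate is within $8\|c(\Pi_0)\|/(\theta\sqrt\Gamma)\le0.08\,\omega$ of $\Pi_0$, and $\|c\|$ never increases. By Lemma 5.1 and induction, all iterates are admissible.

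*Quadratic decrease.* View all blocks as $N\times N$ matrices. The constants in $O(\cdot)$ below are absolute. Extend $\mathcal D$ to $\mathcal B$ by
$$\mathcal D_\Pi Y=(I-\Pi)A(I-\Pi)Y\Pi-(I-\Pi)Y\Pi A\Pi.$$
This operator has norm at most $2\|A\|$, and it is $O(\|A\|)$-Lipschitz as a function of the projector.

The matrices $U_1,U_2$ are within $O(\|Z\|)$ of the coordinate inclusions. So (C.1) gives
$$\|c^+-(c+\mathcal DZ)\|=O\big(\|Z\|\|c\|+\|b\|\|Z\|^2\big)=O\big(\|c\|^2/\sqrt\Gamma\big).$$
The normal equations state that $\mathcal D_\Pi^*(c+\mathcal DZ)=0$. Therefore
$$\mathcal D_{\Pi^+}^*c^+=(\mathcal D_{\Pi^+}-\mathcal D_\Pi)^*c^++\mathcal D_\Pi^*(c^+-c-\mathcal DZ),$$
and this has norm $O(\|A\|\|c\|^2/\sqrt\Gamma)$.

By part 1 of Lemma 5.2, the projection of $c^+$ onto the range of $\mathcal D_{\Pi^+}$ has norm at most $\|\mathcal D_{\Pi^+}^*c^+\|/\sqrt\Gamma$. If the iteration does not stop at $\Pi^+$, this projection has norm greater than $\theta\|c^+\|$. Writing $x=\|c\|/\sqrt\Gamma$, we conclude that
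$$x^+\le Cx^2,\qquad\text{where }1\le C=O\big(1+\|A\|/(\theta\sqrt\Gamma)\big).$$

*Termination.* By (C.2), after $O(\theta^{-2}\log2C)$ iterations we have stopped or reached $Cx\le1/2$. After $i$ further iterations without stopping, $x\le2^{-2^i}$. Part 3 of Lemma 5.2 requires $x\ge\exp(-1-\Delta(A)/\Gamma)$. Hence $i=O(\log(2+\Delta(A)/\Gamma))$. ∎
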